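\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[On Schr\"odinger Operators on the Two--Torus]{On the Multiplicities and the Eigenfunctions of Schr\"odinger Operators on the Two--Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a nonconstant real potential on the square two--torus, or on any rational flat two--torus. We show that if $V$ is a trigonometric polynomial, then the eigenvalues of $-\Delta+V$ have bounded multiplicity and the normalised eigenfunctions are uniformly bounded. If $V$ is real analytic, we show that an eigenvalue $\lambda$ has multiplicity $O((\log\lambda)^2)$ and that its normalised eigenfunctions are $O(\log\lambda)$. On the square torus, both bounds are attained, up to powers of $\log\log\lambda$, by a dense set of analytic potentials. We also find the corresponding exponents for every Gevrey class. Thus the theorem of Wang \cite{Wang} for generic trigonometric polynomials holds for all nonconstant ones, but does not extend to all analytic potentials.
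\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a smooth real function on the torus $\R^2/(2\pi\Z)^2$, and consider the equation
\begin{equation}\label{eq:main}
H\varphi=\lambda\varphi,\qquad H:=-\Delta+V.
\end{equation}
We write $\mult(\lambda)$ for the dimension of its space of solutions. When $V=0$, this is the number of integer solutions of
$$
x^2+y^2=\lambda,
$$
which infinitely often exceeds $\exp(c\log\lambda/\log\log\lambda)$ for some $c>0$. The ratios $\|\varphi\|_{L^\infty}/\|\varphi\|_{L^2}$ are then unbounded, although Zygmund \cite{Zyg} showed that the ratios $\|\varphi\|_{L^4}/\|\varphi\|_{L^2}$ are bounded.

Toth and Zelditch \cite{TZ} studied the problem of deciding which Laplace and Schr\"odinger operators have uniformly bounded eigenfunctions. They obtained rigidity theorems for quantum completely integrable systems.

Wang \cite{Wang} considered equation \eqref{eq:main} when $V$ is a trigonometric polynomial satisfying a genericity condition. She proved that the multiplicities are then bounded, and that the Fourier series of each eigenfunction is exponentially localised about a bounded number of frequencies. In particular, the $L^p$ norms of the normalised eigenfunctions are bounded.

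Her theorem leaves two questions open. Is there a nonconstant trigonometric polynomial which fails to break up the large eigenspaces of the Laplacian? And what happens when $V$ is analytic? In this paper we answer both.

\section{Main Results}

Let $\Gamma\subset\R^2$ be a lattice such that $|k|^2\in\Z$ for all $k\in\Gamma$. Let $\T:=\R^2/2\pi\Gamma^*$, with its probability Haar measure, where $\Gamma^*$ is the dual lattice. Up to scaling, these are the rational flat two--tori, and $\Gamma=\Z^2$ gives the square one. The functions $e_n(x):=e^{in\cdot x}$, for $n\in\Gamma$, form an orthonormal basis of $L^2(\T)$. We put $\wh f(n):=\langle f,e_n\rangle$.

\begin{thm}\label{thm:trig}
Let $V$ be a nonconstant real trigonometric polynomial on $\T$, and let $\tau>0$. There is a constant $M$ with the following property. For every eigenvalue $\lambda$ of $H$ there is a set $S\subset\Gamma$ with $\#S\le M$ such that all solutions of \eqref{eq:main} satisfy
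$$
|\wh\varphi(n)|\le\max_{p\in S}|\wh\varphi(p)|\,e^{-\tau|n-p|}\qquad\text{for all}\quad n\in\Gamma.
$$
In particular, $\mult(\lambda)\le M$ and $\|\varphi\|_{L^\infty}\le C\|\varphi\|_{L^2}$, with $C$ independent of $\lambda$ and $\varphi$.
\end{thm}

Fix $a\in(0,1]$. For $\sigma\ge0$, let $\cA_\sigma$ be the space of functions on $\T$ with
$$
\|f\|_\sigma:=\sum_{k\in\Gamma}|\wh f(k)|\,e^{\sigma|k|^a}<\infty.
$$
The union of the $\cA_\sigma$ with $\sigma>0$ is the class of real analytic functions if $a=1$, and the Gevrey class of order $1/a$ if $a<1$.

\begin{thm}\label{thm:upper}
Let $\sigma>0$ and let $V\in\cA_\sigma$ be real and nonconstant. There is a constant $C$ such that, for all $\lambda\ge2$ and all solutions of \eqref{eq:main},
$$
\mult(\lambda)\le C(\log\lambda)^{2/a}\qquad\text{and}\qquad \|\varphi\|_{L^\infty}\le C(\log\lambda)^{1/a}\|\varphi\|_{L^2}.
$$
\end{thm}

Neither exponent can be lowered.

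\begin{thm}\label{thm:lower}
Let $\Gamma=\Z^2$ and $\sigma>0$. There are $c>0$ and a dense set of potentials $V$ among the real functions in $\cA_\sigma$ for which $H$ has infinitely many eigenvalues $\lambda$, with eigenfunctions $\varphi$, such that
$$
\mult(\lambda)\ge c\left(\frac{\log\lambda}{(\log\log\lambda)^2}\right)^{2/a}
\quad\text{and}\quad
\frac{\|\varphi\|_{L^\infty}}{\|\varphi\|_{L^2}}\ge c\left(\frac{\log\lambda}{(\log\log\lambda)^2}\right)^{1/a}.
$$
\end{thm}

We do not determine the correct power of $\log\log\lambda$, and our results do not cover irrational tori or higher dimensions.

Dividing the frequencies into resonant and nonresonant ones is standard for periodic operators (see \cite{FKT,Fri}). The plan of separating the lattice points on a circle by means of the perturbation series is that of \cite{Wang}. We need no genericity because the second order term of this series is strictly convex along the circle, between its poles, for every nonconstant potential. To prove Theorem \ref{thm:lower}, we give this term many poles and use Fourier coefficients of $V$ to cancel the entries of a finite matrix. This way of producing multiple eigenvalues is in the spirit of Colin de Verdi\`ere \cite{CdV}.

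\section{Preliminary Results}

\subsection{Notations and terminology}

The \emph{frequencies} of a function $f$ are the $k\in\Gamma$ with $\wh f(k)\ne0$. Since $|k+l|^a\le|k|^a+|l|^a$, each $\cA_\tau$ is a Banach algebra. We put
$$
\|\nabla f\|_\tau:=\sum_{k\in\Gamma}|k|\,|\wh f(k)|\,e^{\tau|k|^a}.
$$
Dot products are bilinear, and $\|\nabla f\cdot\nabla g\|_\tau\le\|\nabla f\|_\tau\|\nabla g\|_\tau$. Nonzero vectors of $\Gamma$ have length at least $1$, so $\|f\|_\tau\le\|\nabla f\|_\tau$ whenever $\wh f(0)=0$. For $k\ne0$ and $\xi\in\R^2$, we write
$$
\rho_k(\xi):=\frac{|k\cdot\xi|}{|k|}
$$
for the distance from $\xi$ to the line $k^\perp$.

\subsection{Lattice points on circles}

The covolume of $\Gamma$ is at least $\sqrt3/2$, because its nonzero vectors have length at least $1$. The next lemma goes back to \cite{Jar}.

\begin{lem}[Jarn\'ik]\label{lem:jarnik}
An arc of length less than $R^{1/3}$ on a circle of radius $R$ contains at most two points of $\Gamma$.
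\end{lem}

\begin{proof}
Three such points would form a triangle of area at least $\sqrt3/4$. But this area is the product of the three sides divided by $4R$, which is less than $1/4$.
\end{proof}

We also use two classical facts. The circle $|n|=R$ contains $R^{o(1)}$ points of $\Z^2$ at most. For $Q\ge5$, there are $\gg Q/\log Q$ primes $p\le Q$ with $p\equiv1\pmod4$.

\subsection{A maximum principle}

All our decay estimates come from the following lemma. A maximum over the empty set is taken to be $0$.

\begin{lem}\label{lem:max}
Let $S\subset\Gamma$ be finite, $\varphi\in L^2(\T)$ and $0<\eta<1$. Suppose that for each $n\notin S$ there is $w_n\in\cA_\tau$ with
$$
\|w_n\|_\tau\le\eta\qquad\text{and}\qquad\langle\varphi,e_n(1+w_n)\rangle=0.
$$
Put $E(n):=\max_{p\in S}|\wh\varphi(p)|e^{-\tau|n-p|^a}$. Then $|\wh\varphi(n)|\le E(n)$ for all $n$, and $|\wh\varphi(n)|\le\eta E(n)$ for $n\notin S$.
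\end{lem}

\begin{proof}
Let $\varepsilon>0$ and $F:=E+\varepsilon$. Then $F(n+k)\le e^{\tau|k|^a}F(n)$, and $A:=\sup|\wh\varphi|/F$ is finite. For $n\in S$ we have $|\wh\varphi(n)|\le F(n)$, while for $n\notin S$ we have
$$
|\wh\varphi(n)|\le\sum_k|\wh w_n(k)|\,|\wh\varphi(n+k)|\le\eta AF(n).
$$
Hence $A\le\max\{1,\eta A\}$, so $A\le1$. Now let $\varepsilon\to0$.
\end{proof}

\section{An approximate eigenfunction}

Let $L\ge1$. Let $U\ne0$ be a real trigonometric polynomial whose set of frequencies $\Omega$ lies in $0<|k|\le L$. On the set where $\rho_k(\xi)\ge|k|$ for all $k\in\Omega$, we define
\begin{equation}\label{eq:G}
G(\xi):=\sum_{k\in\Omega}\frac{|\wh U(k)|^2}{4\rho_k(\xi)^2-|k|^2}.
\end{equation}
On this set,
\begin{equation}\label{eq:Gsize}
\frac14\sum_{k\in\Omega}\frac{|\wh U(k)|^2}{\rho_k^2}\le G\le\frac13\sum_{k\in\Omega}\frac{|\wh U(k)|^2}{\rho_k^2}.
\end{equation}
We also put
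$$
\kappa_\tau:=2\Big(\sum_{k\in\Omega}e^{2\tau|k|^a}\Big)^{1/2}.
$$

\subsection{The expansion to second order}

Let $\rho\ge2L$, and assume that $n\in\Gamma$ satisfies
\begin{equation}\label{eq:nonres}
\rho_k(n)\ge\rho\qquad\text{for all}\quad k\in\Gamma\quad\text{with}\quad0<|k|\le2L.
\end{equation}
As in the WKB method, we expand the logarithm of the eigenfunction. For $\psi=e_n\exp(u)$ we have
$$
(-\Delta+U)\psi=\big(|n|^2+Du-\nabla u\cdot\nabla u+U\big)\psi,\qquad D:=-\Delta-2in\cdot\nabla.
$$
The operator $D$ multiplies $e_k$ by $|k|^2+2k\cdot n$. By \eqref{eq:nonres}, this number has absolute value at least $|k|\rho_k(n)$ when $0<|k|\le2L$. So we may define trigonometric polynomials of mean zero by
$$
u_1:=-D^{-1}U,\qquad u_2:=D^{-1}\big(b-\wh b(0)\big),\qquad\text{where}\quad b:=\nabla u_1\cdot\nabla u_1.
$$
The mean of $b$ is
$$
\wh b(0)=\sum_{k\in\Omega}\frac{|k|^2|\wh U(k)|^2}{(|k|^2+2k\cdot n)(|k|^2-2k\cdot n)}=-G(n).
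$$
With $u:=u_1+u_2$, we therefore get
$$
Du-\nabla u\cdot\nabla u+U=G(n)+r,\qquad r:=-2\nabla u_1\cdot\nabla u_2-\nabla u_2\cdot\nabla u_2.
$$

Now let $\tau\ge0$ be such that $\|U\|_\tau\le\rho$, and put $\varepsilon:=\|\nabla u_1\|_\tau$. By \eqref{eq:Gsize} and the Cauchy--Schwarz inequality,
$$
\varepsilon\le\sum_{k\in\Omega}\frac{|\wh U(k)|e^{\tau|k|^a}}{\rho_k(n)}\le\min\left\{\frac{\|U\|_\tau}{\rho},\ \kappa_\tau G(n)^{1/2}\right\}.
$$
In particular $\varepsilon\le1$. Since $\|\nabla u_2\|_\tau\le\varepsilon^2/\rho$, we have $\|u\|_\tau\le2\varepsilon$ and $\|r\|_\tau\le3\varepsilon^3/\rho$. This proves the following lemma.

\begin{lem}\label{lem:quasi}
If $\rho\ge2L$ and $n$ satisfies \eqref{eq:nonres}, then there are trigonometric polynomials $u^{(n)}$ and $r_n$ such that $\psi_n:=e_n\exp(u^{(n)})$ satisfies
$$
(-\Delta+U)\psi_n=\big(|n|^2+G(n)+r_n\big)\psi_n.
$$
For every $\tau\ge0$ with $\|U\|_\tau\le\rho$, we have
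$$
\|u^{(n)}\|_\tau\le\frac{2\|U\|_\tau}{\rho}\qquad\text{and}\qquad\|r_n\|_\tau\le\frac{3\kappa_\tau^3\,G(n)^{3/2}}{\rho}.
$$
\end{lem}

\subsection{The second order term is convex}

\begin{lem}\label{lem:convex}
Parametrise a circle centred at the origin by arc length. On every arc where $G$ is defined, we have
$$
G''\ge G^2/\|U\|_{L^2}^2.
$$
\end{lem}

\begin{proof}
Let $R_0$ be the radius. On such an arc, each $\rho_k$ with $k\in\Omega$ is positive and satisfies $\rho_k''=-\rho_k/R_0^2$ and $(\rho_k')^2+\rho_k^2/R_0^2=1$. Hence, for $m\ge1$,
$$
(\rho_k^{-m})''=m\rho_k^{-m-2}\big((m+1)(\rho_k')^2+\rho_k^2/R_0^2\big)\ge m\rho_k^{-m-2}.
$$
We expand $(4\rho_k^2-|k|^2)^{-1}=\sum_{j\ge0}|k|^{2j}(2\rho_k)^{-2j-2}$. All the terms are convex. Keeping only the first one and applying the Cauchy--Schwarz inequality, we get
$$
G''\ge\frac12\sum_{k\in\Omega}\frac{|\wh U(k)|^2}{\rho_k^4}\ge\frac{1}{2\|U\|_{L^2}^2}\Big(\sum_{k\in\Omega}\frac{|\wh U(k)|^2}{\rho_k^2}\Big)^2.
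$$
The lemma now follows from \eqref{eq:Gsize}.
\end{proof}

\section{Bounding the multiplicity in terms of the degree}\label{sec:upper}

Let $\tau>0$ and let $V\in\cA_\tau$ be real and nonconstant. Subtracting a constant from $V$ only shifts the eigenvalues, so we assume that $\wh V(0)=0$. Let $\lambda=R^2$ be an eigenvalue. In this section $R$ is large, and implied constants depend only on $V,\Gamma,\tau,a$.

Let $L\ge1$ and let $U:=\sum_{|k|\le L}\wh V(k)e_k$. We assume that
\begin{equation}\label{eq:hyp}
L\le R^{0.01},\qquad\kappa_\tau\le R^{0.01},\qquad\|V-U\|_\tau\le R^{-4}.
\end{equation}
We put $\rho:=R^{0.4}$ and $T:=2\|V\|_\tau$.

Call $n\in\Gamma$ \emph{good} if there is a smooth function $g$ with
$$
(H-\lambda)g=e_n(1+w_n)\qquad\text{and}\qquad\|w_n\|_\tau\le1/2.
$$
Every solution of \eqref{eq:main} is orthogonal to $(H-\lambda)g$. So Lemma \ref{lem:max} applies to all these solutions, with $S$ the set of points which are not good. If $||n|^2-\lambda|\ge T$, then $n$ is good, as we see by taking $g=e_n/(|n|^2-\lambda)$. Thus,
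\begin{equation}\label{eq:annulus}
||n|^2-\lambda|<T\qquad\text{for all}\quad n\in S.
\end{equation}
We count the points of $S$ in two cases.

\subsection{The case when \eqref{eq:nonres} fails}

Fix $k\in\Gamma$ with $0<|k|\le2L$, and consider the points $n\in S$ with $\rho_k(n)<\rho$. Let $x$ and $y$ be the coordinates of $n$ along $k$ and $k^\perp$. Since $|x|<R^{0.4}$, inequality \eqref{eq:annulus} gives
$$
|y|=R+O(R^{-0.2}).
$$
On the other hand, $y|k|=\pm\det(k,n)$ is an integer multiple of the covolume of $\Gamma$. So the possible values of $y$ are $\gg R^{-0.01}$ apart, and at most two of them occur. For each of these, \eqref{eq:annulus} confines $|x|$ to an interval of length $\sqrt{2T}$. This leaves $O(1)$ points for each $k$, and $O(L^2)$ points in all.

\subsection{The case when \eqref{eq:nonres} holds}

Let $n\in S$ satisfy \eqref{eq:nonres}. We have $\|U\|_{L^2}\gg1$ because $V\ne0$, and $\rho\le\rho_k(n)\ll R$ for $k\in\Omega$. Hence \eqref{eq:Gsize} gives
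\begin{equation}\label{eq:Grange}
R^{-2}\ll G(n)\ll R^{-0.8}.
\end{equation}
Put $d_n:=|n|^2+G(n)-\lambda$. By Lemma \ref{lem:quasi},
$$
(H-\lambda)\psi_n=e_n\exp(u^{(n)})\,(d_n+r_n+V-U),
$$
where $\|u^{(n)}\|_\tau\ll R^{-0.4}$. By \eqref{eq:hyp} and \eqref{eq:Grange}, we also have
$$
\|r_n+V-U\|_\tau\le3G(n)^{3/2}R^{-0.37}+R^{-4}\ll G(n)^{3/2}R^{-0.37}.
$$
If $|d_n|>G(n)^{3/2}R^{-0.36}$, then $g=\psi_n/d_n$ would show that $n$ is good. Therefore,
\begin{equation}\label{eq:dn}
\big||n|^2+G(n)-\lambda\big|\le G(n)^{3/2}R^{-0.36}.
\end{equation}

In particular $|n|^2-\lambda=o(1)$. As $|n|^2$ is an integer, it equals the integer $N$ nearest to $\lambda$. Put $v:=\lambda-N$, which does not depend on $n$. Inequality \eqref{eq:dn} gives $v=G(n)(1+o(1))$. So $R^{-2}\ll v\ll R^{-0.8}$, and
\begin{equation}\label{eq:band}
|n|^2=N,\qquad|G(n)-v|\le\beta,\qquad\text{where}\quad\beta:=2v^{3/2}R^{-0.36}\le v/2.
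\end{equation}

Remove from the circle $|\xi|^2=N$ the points with $\rho_k(\xi)<\rho$ for some $k\in\Omega$. Each pair $\pm k$ removes two open arcs, so at most $\#\Omega$ arcs remain. On each of them $G$ is convex, so the condition $|G-v|\le\beta$ defines at most two subarcs. Let $\ell$ be the length of one such subarc. By Lemma \ref{lem:convex}, we have $G''\gg v^2$ on it. The sum of the values of $G$ at its ends, minus twice the value at its midpoint, is thus $\gg v^2\ell^2$. This quantity is also at most $4\beta$. Hence,
$$
\ell^2\ll\beta v^{-2}\ll v^{-1/2}R^{-0.36}\ll R^{0.64}.
$$
Since $0.32<1/3$, Lemma \ref{lem:jarnik} shows that the subarc contains at most two points of $\Gamma$. So this case contributes at most $4\#\Omega\ll L^2$ points.

Together, the two cases give the next lemma.

\begin{lem}\label{lem:count}
If $R$ is large and \eqref{eq:hyp} holds, then $\#S\ll L^2$.
\end{lem}

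\subsection{The proofs of Theorems \ref{thm:trig} and \ref{thm:upper}}

By Lemma \ref{lem:max}, every solution of \eqref{eq:main} satisfies
$$
|\wh\varphi(n)|\le\max_{p\in S}|\wh\varphi(p)|e^{-\tau|n-p|^a}\qquad\text{for all}\quad n\in\Gamma.
$$
So the restriction of $\wh\varphi$ to $S$ determines $\varphi$, and $\mult(\lambda)\le\#S$. Summing over $n$, we also get
$$
\|\varphi\|_{L^\infty}\ll\sum_{p\in S}|\wh\varphi(p)|\le(\#S)^{1/2}\|\varphi\|_{L^2}.
$$
These conclusions and \eqref{eq:annulus} do not require $\lambda$ to be large. The finitely many small eigenvalues therefore only affect the constants.

For Theorem \ref{thm:trig}, we take $a=1$ and a fixed $L$ such that $U=V$. Then \eqref{eq:hyp} holds for large $R$, and $\#S\ll1$.

For Theorem \ref{thm:upper}, we take $\tau:=\sigma/1000$ and define $L$ by $\sigma L^a=5\log R$. Then
$$
\kappa_\tau\ll Le^{\tau L^a}=LR^{0.005},\qquad\|V-U\|_\tau\le e^{-(\sigma-\tau)L^a}\|V\|_\sigma=R^{-4.995}\|V\|_\sigma.
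$$
So \eqref{eq:hyp} holds for large $R$, and $\#S\ll(\log R)^{2/a}$. \qed

\section{A circle with points in many prescribed directions}

From now on $\Gamma=\Z^2$, which we identify with $\Z[i]$. This section supplies the circles on which the large eigenspaces will be built.

\begin{lem}\label{lem:circle}
Let $B\ge1$, let $s$ be sufficiently large in terms of $B$, and let $\Theta$ be a finite set of lines through the origin. There is a positive integer $N=R^2$ with $\log R\asymp s(\log s)^2$, the implied constants being absolute, such that:
\begin{itemize}
\item[(i)] at least half of the lines of $\Theta$ make an angle at most $e^{-s}$ with some $n\in\Z^2$ satisfying $|n|^2=N$;
\item[(ii)] if $p,k\in\Z^2$ satisfy $||p|^2-N|\le R^{1/2}$ and $0<|k|\le s^B$, then $\rho_k(p)\ge R^{0.4}$.
\end{itemize}
\end{lem}

For the proof, put $\delta:=e^{-2s}$. For $z\ne0$, let $\vartheta(z):=(\arg z)/\pi\in\R/\Z$. In the same way, we view $\Theta$ as a subset of $\R/\Z$. Given a list $\vartheta_1,\ldots,\vartheta_h$ in $\R/\Z$, let $X$ be the set of points within $\delta$ of one of the sums $\pm\vartheta_1\pm\cdots\pm\vartheta_h$, and let $|X|$ be its measure. The empty list gives $X=[-\delta,\delta]$. Appending $\vartheta$ to the list replaces $X$ by $(X+\vartheta)\cup(X-\vartheta)$. This multiplies the measure by at least $3/2$ provided that
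\begin{equation}\label{eq:grow}
|X\cap(X+2\vartheta)|\le|X|/2.
\end{equation}

\subsection{The case when $X$ is small}

We claim that there is an absolute constant $C_1\ge2$ with the following property. If $1\le j\le s$ is an integer and $|X|<(C_1s)^{-j}$, then \eqref{eq:grow} holds with $\vartheta=\vartheta(z)$ for some nonzero $z\in\Z[i]$ such that
$$
|z|^2\le Q:=e^{2s/j}.
$$

There are $J\gg Q/\log Q$ primes $p\le Q$ with $p\equiv1\pmod4$. For each of them, choose one Gaussian prime $\varpi_p$ of norm $p$. Let $\nu$ be the uniform probability measure on the points $2\vartheta(\varpi_p)$. Suppose that \eqref{eq:grow} fails for all $\vartheta(\varpi_p)$. Averaging over $p$ and using Parseval's identity, we get
$$
\sum_{m\in\Z}|\wh{1_X}(m)|^2|\wh\nu(m)|\ge|X|/2,\qquad\text{while}\qquad\sum_{m\in\Z}|\wh{1_X}(m)|^2=|X|.
$$
By Jensen's inequality, the convolution $f:=1_X*\nu^{*j}$ satisfies $\int f^2\ge4^{-j}|X|$. Since $\int f=|X|$, we have $\sup f\ge4^{-j}$.

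The atoms of $\nu^{*j}$ are the points $2\vartheta(w)$, where $w$ is a product of $j$ of the $\varpi_p$. If $w$ and $w'$ come from different multisets of primes, then $w\overline{w'}$ lies on neither coordinate axis, by unique factorisation. Its modulus is at most $Q^j=1/\delta$, so its argument is at distance at least $\delta$ from $(\pi/2)\Z$. Thus the atoms have mass at most $j!/J^j$ and are at least $2\delta/\pi$ apart. Every component of $X$ has length at least $2\delta$, so a translate of $-X$ contains at most $3|X|/\delta$ atoms. Hence,
$$
4^{-j}\le\sup f\le3|X|\,j!\,(Q/J)^j.
$$
As $jQ/J\ll j\log Q=2s$, this gives $|X|\ge(C_1s)^{-j}$ for a suitable $C_1$, and the claim follows.

We start from the empty list. As long as $|X|<(C_1s)^{-1}$, we apply the claim with the largest $j$ such that $|X|<(C_1s)^{-j}$. This $j$ is at most $s$ because $|X|\ge e^{-2s}$. Each value of $j$ is used $O(\log s)$ times. So the Gaussian integers chosen in this way satisfy
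$$
\sum\log|z|\ll\sum_{j\le s}\frac{s\log s}{j}\ll s(\log s)^2.
$$

\subsection{The case when $X$ is large}

Now $|X|\ge(C_1s)^{-1}$. The mean of $|X\cap(X+2\vartheta)|$ over $\vartheta\in\R/\Z$ is $|X|^2$, so \eqref{eq:grow} has a solution as long as $|X|\le1/2$. After appending $O(\log s)$ more elements, we thus have $|X|\ge1/2$. By averaging again, there is $\vartheta_0$ such that $X+\vartheta_0$ contains at least half of $\Theta$.

We approximate each of these last $O(\log s)$ elements, including $\vartheta_0$, to within $\delta$ by some $\vartheta(z)$ with $z\in\Z[i]$ and $|z|\ll1/\delta$. Let $z_0,z_1,\ldots,z_h$ be all the Gaussian integers chosen so far, with $z_0$ corresponding to $\vartheta_0$. The products $z_0z_1'\cdots z_h'$, where $z_i'\in\{z_i,\overline{z_i}\}$, have a common norm $N_0$, and
$$
\log N_0\le C_2s(\log s)^2
$$
for an absolute constant $C_2\ge1$. At least half of the lines of $\Theta$ make an angle $O(\delta\log s)$ with one of these products.

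\subsection{Adjusting the radius}

Put $A:=\exp(2C_2s(\log s)^2)\ge N_0^2$ and $\gamma:=s^{-2B}/100$. For each $k\ne0$, the set of $t\in[A,A+1]$ with $\dist(t|k|,\Z)<\gamma$ has measure at most $6\gamma$. There are at most $9s^{2B}$ vectors $k$ with $|k|\le s^B$. So we can choose $t\in[A,A+1]$ such that
\begin{equation}\label{eq:t}
\dist(t|k|,\Z)\ge\gamma\qquad\text{whenever}\quad0<|k|\le s^B.
\end{equation}
We set
$$
x:=\big\lfloor t/\sqrt{N_0}\big\rfloor,\qquad y:=\big\lfloor(t^2/N_0-x^2)^{1/2}\big\rfloor,\qquad N:=N_0(x^2+y^2).
$$
Then $x\gg A^{3/4}$, $y\ll x^{1/2}$ and $0\le t^2-N\le N_0(2y+1)$. With $R=\sqrt N$, this gives
$$
|t-R|\ll N_0^{3/4}A^{-1/2}\le A^{-1/8}.
$$
Multiplication by $x+iy$ sends the points of norm $N_0$ to points of norm $N$, and rotates them through an angle $O(A^{-3/8})$. This proves (i).

Suppose that $p$ and $k$ violate (ii). Then the component of $p$ along $k^\perp$ has length $R+O(R^{-0.2})$. So the integer $|\det(k,p)|$ equals $t|k|+O(s^BA^{-1/8})$, which contradicts \eqref{eq:t} for large $s$. Lemma \ref{lem:circle} is proved. \qed

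\section{Potentials with large multiplicities}

Here we prove Theorem \ref{thm:lower}. Let $V_0$ be a real trigonometric polynomial and let $0<\varepsilon_0<1$. It suffices to find a suitable $V$ with $\|V-V_0\|_\sigma\le\varepsilon_0$. We may assume that $\wh V_0(0)=0$.

\subsection{A compact set of potentials}

We construct, one after another, compact convex sets $\cB_1,\cB_2,\ldots$ in finite dimensional spaces of real trigonometric polynomials. Stage $j$ depends on a number $s$, which is taken sufficiently large in terms of $\sigma,a,V_0,\varepsilon_0$ and the earlier stages. We mostly omit the index $j$.

Put $L:=(s/(10\sigma))^{1/a}$. Consider the primitive vectors $K\in\Z^2$ with $L/2<|K|\le L$, one from each pair $\pm K$. There are $\gg L^2$ of them, with an absolute constant. We apply Lemma \ref{lem:circle} to the lines $K^\perp$, with $B:=2/a$. We obtain $N=R^2$, a set $\cK$ containing at least half of these vectors, and points
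$$
n_K\in\cC:=\{n\in\Z^2:|n|^2=N\}\qquad(K\in\cK)
$$
such that $n_K$ makes an angle at most $e^{-s}$ with $K^\perp$. Two nonparallel integer vectors of length at most $L$ span lines at an angle at least $L^{-2}$. Hence the $n_K$ are distinct, and
\begin{equation}\label{eq:angles}
\begin{gathered}
R^{0.4}\le\rho_K(n_K)\le e^{-s}R,\\
\rho_k(n_K)\gg RL^{-2}\qquad\text{if}\quad0<|k|\le L,\quad k\ne\pm K.
\end{gathered}
\end{equation}

Let $\cD:=\{m-n:m,n\in\cC,\ m\ne n\}$, so that $\#\cD\le R^{o(1)}$. If $k=m-n\in\cD$, then $\rho_k(n)=|k|/2$. By Lemma \ref{lem:circle} (ii), we must have $|k|>s^{2/a}$. Thus,
\begin{equation}\label{eq:far}
|k|>2L\qquad\text{and}\qquad e^{-\sigma|k|^a}\le e^{-\sigma s^2}\le R^{-10}\qquad\text{for all}\quad k\in\cD.
\end{equation}
We put
$$
v:=L^5R^{-2}\qquad\text{and}\qquad\lambda=\lambda_j:=N+v.
$$
Let $\cB_j$ be the set of all sums $Y+W$, where
\begin{equation}\label{eq:Y}
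Y=\sum_{K\in\cK}t_K\sqrt{2v}\,\rho_K(n_K)\,(e_K+e_{-K}),\qquad\frac12\le t_K\le\frac32,
\end{equation}
and $W$ is real, has its frequencies in $\cD$, and satisfies
\begin{equation}\label{eq:W}
|\wh W(k)|\le R^{-5}e^{-\sigma|k|^a}\qquad\text{for all}\quad k\in\cD.
\end{equation}
By \eqref{eq:angles}, we have
$$
\|Y\|_{2\sigma}\ll L^{9/2}e^{-4s/5}\qquad\text{and}\qquad\|W\|_\sigma\le R^{-5+o(1)}.
$$
Both bounds tend to $0$ as $s\to\infty$. So we may require that every element of $\cB_j$ has $\sigma$--norm at most $2^{-j}\varepsilon_0$, and at most $2^{-j}R_i^{-5}$ for all $i<j$. We also require that $\lambda_j>j$, and that the frequencies of $V_0$ and of the earlier stages have length at most $L/2$. Different stages then use disjoint sets of frequencies.

The set
$$
\cB:=V_0+\cB_1+\cB_2+\cdots
$$
is convex and compact in $\cA_\sigma$. The numbers $t_K$ and $\wh W(k)$ of all the stages are coordinates on $\cB$, and the norm topology of $\cB$ is the product topology.

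\subsection{Reduction to a finite matrix}

Fix a stage $j$ and let $V\in\cB$. We write $V=U+Z$, where $U$ consists of $V_0$, the terms from the earlier stages and $Y$, while $Z$ consists of $W$ and the terms from the later stages. Then $U$ has its frequencies in $0<|k|\le L$, and
\begin{equation}\label{eq:UZ}
\|U\|_{2\sigma}\ll1,\qquad\|Z\|_\sigma\le R^{-5+o(1)}.
\end{equation}
In this subsection and the next, implied constants may depend on $\sigma,a,V_0$ and the earlier stages. They do not depend on $s$, on the later stages or on $V$. The symbol $o(\cdot)$ refers to $s\to\infty$, with the same uniformity.

Let $P$ be the orthogonal projection onto the span of the $e_n$ with $n\in\cC$, and put $P^\perp:=1-P$ and $H_F:=-\Delta+F$. By Lemma \ref{lem:circle} (ii), every $p$ with $||p|^2-N|\le R^{1/2}$ satisfies \eqref{eq:nonres} with $\rho=R^{0.4}$. For such $p$, we let $\psi_p$ be the function attached to $U$ by Lemma \ref{lem:quasi}.

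\begin{lem}\label{lem:reduce}
Let $(F,\tau)$ be either $(U,2\sigma)$ or $(V,\sigma)$. For each $n\in\cC$ there is a unique $\varphi_n^F$ in the domain of $H_F$ with
$$
P\varphi_n^F=e_n\qquad\text{and}\qquad P^\perp(H_F-\lambda)\varphi_n^F=0.
$$
It depends continuously on $V\in\cB$, and
\begin{equation}\label{eq:decay}
|\wh{\varphi_n^F}(p)|\ll R^{-0.4}e^{-\tau|p-n|^a}\qquad\text{for all}\quad p\ne n.
\end{equation}
\end{lem}

\begin{proof}
We first show that for each $p\notin\cC$ there is a smooth $g_p$ with $Pg_p=0$ and
\begin{equation}\label{eq:gp}
(H_F-\lambda)g_p=(|p|^2-\lambda)\,e_p(1+w_p),\qquad\|w_p\|_\tau\ll R^{-0.4}.
\end{equation}
Note that $||p|^2-\lambda|\ge1/2$. If $||p|^2-N|>R^{1/2}$, we take $g_p:=e_p$. Otherwise, we take $g_p:=P^\perp\psi_p$. Then
$$
(H_F-\lambda)g_p=\big(|p|^2-\lambda+G(p)+r_p+F-U\big)\psi_p-(F-v)P\psi_p.
$$
We have $G(p)\ll R^{-0.8}$ and $\kappa_\tau\ll Le^{s/5}=R^{o(1)}$. By Lemma \ref{lem:quasi} and \eqref{eq:UZ}, the functions $G(p)+r_p+F-U$ and $e_{-p}\psi_p-1$ have $\tau$--norm $O(R^{-0.4})$. So does $e_{-p}P\psi_p$, because $p\notin\cC$. This gives \eqref{eq:gp}.

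Suppose that $P^\perp(H_F-\lambda)\varphi=0$. Then $\varphi$ is orthogonal to every $(H_F-\lambda)g_p$. So Lemma \ref{lem:max} applies with $S=\cC$ and $\eta\ll R^{-0.4}$. In particular, $\varphi=0$ if $P\varphi=0$. Hence $P^\perp(H_F-\lambda)P^\perp$ is injective on the range of $P^\perp$. It is self-adjoint with compact resolvent, so it is invertible there, and
$$
\varphi_n^F=e_n-\big(P^\perp(H_F-\lambda)P^\perp\big)^{-1}P^\perp(Fe_n).
$$
This formula gives existence, uniqueness and continuity. Lemma \ref{lem:max} gives \eqref{eq:decay} for $p\notin\cC$, and the coefficients with $p\in\cC\setminus\{n\}$ vanish.
\end{proof}

For $m,n\in\cC$, we define $b_F(m,n)$ by
\begin{equation}\label{eq:b}
(H_F-\lambda)\varphi_n^F=\sum_{m\in\cC}b_F(m,n)e_m.
\end{equation}
Then $b_F(m,n)=\langle(H_F-\lambda)\varphi_n^F,\varphi_m^F\rangle$, so the matrix $b_F$ is Hermitian. As $F$ is real, uniqueness gives $\varphi_{-n}^F=\overline{\varphi_n^F}$. It follows that $b_F(-n,-m)=b_F(m,n)$. If $k=m-n\in\cD$, then $(m,n)$ and $(-n,-m)$ are the only pairs in $\cC$ with difference $k$. We may therefore put
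$$
\beta_V(k):=b_V(m,n),\qquad\text{and then}\qquad\beta_V(-k)=\overline{\beta_V(k)}.
$$

\subsection{The entries of the matrix}

Since $b_U(m,n)=\langle(U-v)\varphi_n^U,e_m\rangle$, estimates \eqref{eq:UZ}, \eqref{eq:decay} and \eqref{eq:far} give
\begin{equation}\label{eq:bU}
|b_U(m,n)|\ll e^{-2\sigma|m-n|^a}\le R^{-10}e^{-\sigma|m-n|^a}\qquad\text{for}\quad m\ne n.
\end{equation}
Next, \eqref{eq:b} gives
$$
\langle(H_V-\lambda)\varphi_n^V,\varphi_m^U\rangle=b_V(m,n),\qquad\langle\varphi_n^V,(H_U-\lambda)\varphi_m^U\rangle=b_U(m,n).
$$
Subtracting, we get $b_V(m,n)-b_U(m,n)=\langle Z\varphi_n^V,\varphi_m^U\rangle$.

Write $\varphi_n^V=e_n(1+f)$ and $\varphi_m^U=e_m(1+g)$. By \eqref{eq:decay}, we have $|\wh f(k)|\ll R^{-0.4}e^{-\sigma|k|^a}$ for all $k$, and $\|g\|_\sigma\ll R^{-0.4}$. The last inner product is the Fourier coefficient of $Z(1+f)(1+\overline g)$ at $m-n$. Hence, for all $m,n\in\cC$,
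\begin{equation}\label{eq:diff}
b_V(m,n)=b_U(m,n)+\wh Z(m-n)+O\big(R^{-0.4}\|Z\|_\sigma e^{-\sigma|m-n|^a}\big).
\end{equation}

Now let $n=n_K$. By \eqref{eq:Y} and \eqref{eq:angles}, the terms $k=\pm K$ of \eqref{eq:G} contribute $(t_K^2+o(1))v$ to $G(n)$. The other terms contribute $O(L^4R^{-2})=o(v)$. Lemma \ref{lem:quasi} with $\tau=0$ then gives
$$
G(n)=(t_K^2+o(1))v\qquad\text{and}\qquad\|r_n\|_{L^\infty}\ll L^3v^{3/2}=o(v).
$$
Both $\varphi_n^U$ and $\psi_n$ are within $o(1)$ of $e_n$ in $L^2$. We compute one inner product in two ways. By \eqref{eq:b} and \eqref{eq:bU},
$$
\langle(H_U-\lambda)\varphi_n^U,\psi_n\rangle=(1+o(1))\,b_U(n,n)+O(R^{-10}).
$$
By self-adjointness and Lemma \ref{lem:quasi}, the same number equals
$$
\langle\varphi_n^U,(G(n)-v+r_n)\psi_n\rangle=(t_K^2-1+o(1))v.
$$
As $v\ge R^{-2}$, we get $b_U(n,n)=(t_K^2-1+o(1))v$.

We insert this estimate and \eqref{eq:bU} into \eqref{eq:diff}. Using \eqref{eq:UZ} and the fact that $\wh Z=\wh W$ on $\cD$, we arrive at the following lemma.

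\begin{lem}\label{lem:entries}
Uniformly for $V\in\cB$, $k\in\cD$ and $K\in\cK$, we have
$$
\beta_V(k)=\wh W(k)+o\big(R^{-5}e^{-\sigma|k|^a}\big)\quad\text{and}\quad b_V(n_K,n_K)=(t_K^2-1+o(1))v.
$$
\end{lem}

\subsection{The final step}

We define a map on $\cB$ by making, at all stages at once, the substitutions
$$
\wh W(k)\longmapsto\wh W(k)-\beta_V(k),\qquad t_K\longmapsto t_K-\frac{b_V(n_K,n_K)}{2v}.
$$
The new $W$ and the new $t_K$ are real, by the symmetries of $b_V$. Suppose that $s$ was taken large enough at each stage. By Lemma \ref{lem:entries}, the new $W$ satisfies \eqref{eq:W}, and the new $t_K$ equals
$$
1-\frac{(t_K-1)^2}{2}+o(1)\in\left[\frac12,\frac32\right].
$$
So the map sends $\cB$ to itself. It is continuous because each of its coordinates is. By Schauder's theorem, a continuous self-map of a nonempty compact convex subset of a Banach space has a fixed point. Let $V\in\cB$ be such a point. Then $\|V-V_0\|_\sigma\le\varepsilon_0$.

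At every stage, we have $b_V(m,n_K)=0$ for all $m\in\cC$ and $K\in\cK$. By \eqref{eq:b}, the functions $\varphi_{n_K}^V$ are eigenfunctions of $-\Delta+V$ with eigenvalue $\lambda_j$. They are linearly independent, since $P\varphi_{n_K}^V=e_{n_K}$. As $\log\lambda_j\asymp s(\log s)^2$, we obtain
$$
\mult(\lambda_j)\ge\#\cK\gg s^{2/a}\gg\left(\frac{\log\lambda_j}{(\log\log\lambda_j)^2}\right)^{2/a},
$$
where the constants now depend only on $\sigma$ and $a$.

Finally, let $\phi_1,\ldots,\phi_M$ be an orthonormal basis of this eigenspace. The function $\sum_i|\phi_i|^2$ has mean $M$, so it is at least $M$ at some point $x_0$. The eigenfunction $\varphi:=\sum_i\overline{\phi_i(x_0)}\,\phi_i$ then satisfies $|\varphi(x_0)|\ge M^{1/2}\|\varphi\|_{L^2}$. This gives the second inequality of Theorem \ref{thm:lower}. \qed

\begin{thebibliography}{9}

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. \textbf{63} (1988), 184--193.

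\bibitem{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz, \emph{The perturbatively stable spectrum of a periodic Schr\"odinger operator}, Invent. Math. \textbf{100} (1990), 259--300.

\bibitem{Fri} L. Friedlander, \emph{On the spectrum of the periodic problem for the Schr\"odinger operator}, Comm. Partial Differential Equations \textbf{15} (1990), 1631--1647.

\bibitem{Jar} V. Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.

\bibitem{TZ} J. A. Toth and S. Zelditch, \emph{Riemannian manifolds with uniformly bounded eigenfunctions}, Duke Math. J. \textbf{111} (2002), 97--132; arXiv:math-ph/0002038.

\bibitem{Wang} W.-M. Wang, \emph{Eigenfunction localization for the 2D periodic Schr\"odinger operator}, Int. Math. Res. Not. IMRN (2011), no. 8, 1804--1838; arXiv:1009.0994.

\bibitem{Zyg} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. \textbf{50} (1974), 189--201.

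\end{thebibliography}

\end{document}
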